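\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathbb{M}}
\DeclareMathOperator{\dv}{div}

\title[Bounded extremal domains in $\mathbb{H}^n\times\mathbb{R}$]{Uniqueness of bounded extremal domains and the Faber--Krahn inequality in $\mathbb{H}^n\times\mathbb{R}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\ge2$ and every $\lambda>(n-1)^2/4$ there is, up to isometry, exactly one bounded domain $\Omega_\lambda\subset\HH^n\times\R$ on which the overdetermined system
\[
\Delta u+\lambda u=0\ \text{ in }\Omega_\lambda,\qquad u=0,\quad \partial_\nu u=\mathrm{const}\ \text{ on }\partial\Omega_\lambda
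\]
has a positive solution. We deduce that the domains $\Omega_\lambda$ are the unique minimizers of the first Dirichlet eigenvalue among the open sets of $\HH^n\times\R$ of given volume. The main step is the nondegeneracy of every bounded solution, which follows from a maximum principle for a quotient of Wronskians.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A basic question on a Riemannian manifold is to determine the domains $\Omega$ that support a solution of
\begin{equation}\label{problem}
\left\{
\begin{array}{rcll}
\Delta u+\lambda u&=&0&\text{in }\Omega,\\
u&>&0&\text{in }\Omega,\\
u&=&0&\text{on }\partial\Omega,\\
\partial_\nu u&=&\text{constant}&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
Here $\Omega$ is connected and of class $C^2$, $u\in C^2(\overline\Omega)$, and $\nu$ is the outer unit normal. When $\Omega$ is bounded, $\lambda$ is its first Dirichlet eigenvalue $\lambda_1(\Omega)$, and the last condition says that $\Omega$ is critical for $\lambda_1$ under a volume constraint \cite{EI,PS}. For this reason such domains are called \emph{extremal}.

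\medskip

J. Serrin \cite{Se} showed, by the reflection method of A. D. Alexandrov, that the bounded extremal domains of Euclidean space are balls. R. Molzon \cite{Mo} and S. Kumaresan and J. Prajapat \cite{KP} carried his method over to hyperbolic space and to the hemisphere. In other manifolds, rigidity theorems have been obtained from integral identities for particular equations, and their conclusion is again that the solution depends on one variable; see \cite{ACL} and its references. For \emph{minimizers} of $\lambda_1$ one can also use symmetrization, provided that the isoperimetric regions are geodesic balls. According to a recent preprint of D. Kalaj \cite{Ka}, this is so in the noncompact symmetric spaces of rank one.

\medskip

Much less is known when the optimal domains are not geodesic balls. F. Pacard and P. Sicbaldi \cite{PS} constructed extremal domains close to small balls. M. Dom\'inguez-V\'azquez, A. Enciso and D. Peralta-Salas \cite{DEP} studied semilinear problems in the same perturbative regime, in particular in homogeneous spaces. J. Lamboley and P. Sicbaldi \cite{LS} developed the regularity theory of minimizers of arbitrary volume.

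\medskip

The product $\HH^n\times\R$ is the natural first case. F. Morabito and P. Sicbaldi \cite{MS} found there periodic extremal domains of Delaunay type, extending the Euclidean construction of \cite{Si}; see also \cite{SS,DMS}. Their work is guided by the analogy with hypersurfaces of constant mean curvature. For those, the compact embedded case goes back to W.-T. Hsiang and W.-Y. Hsiang \cite{HH}: reflections give an axis of rotation, and an ordinary differential equation with a first integral then determines the hypersurface from its mean curvature. Reflections give an axis for \eqref{problem} as well. What remains, however, is a free boundary problem in two variables, for which no explicit solution is available.

\medskip

In this paper we show that this problem has exactly one solution. This is the counterpart in $\HH^n\times\R$ of the theorems of Serrin and of Hsiang and Hsiang.

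\begin{theorem}\label{main}
Let $n\ge2$ and $\lambda>(n-1)^2/4$. Up to isometry, there is exactly one bounded domain $\Omega_\lambda\subset\HH^n\times\R$ on which \eqref{problem} has a solution. It is diffeomorphic to a ball, it is invariant under the rotations about a vertical line and the reflection in a horizontal slice, and it depends smoothly on $\lambda$.
\end{theorem}

The bottom of the spectrum of $\HH^n\times\R$ is $(n-1)^2/4$, so the theorem classifies all the bounded extremal domains. It leads to the sharp Faber--Krahn inequality.

\begin{theorem}\label{FK}
The volume $|\Omega_\lambda|$ is a strictly decreasing function of $\lambda$, with range $(0,\infty)$. Every open set $\Omega\subset\HH^n\times\R$ with $|\Omega|=|\Omega_\lambda|$ satisfies
\[
\lambda_1(\Omega)\ge\lambda,
\]
and equality holds only if $\Omega$ is congruent to $\Omega_\lambda$ up to a null set.
\end{theorem}

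To our knowledge both statements are new already in $\HH^2\times\R$. We do not treat $\mathbb S^n\times\R$, where slabs are further bounded solutions, nor the classification of the unbounded domains.

\medskip

We shall prove that \emph{every} bounded solution is nondegenerate, and then deform the curvature of the first factor to zero, where Serrin's theorem applies. Nondegeneracy and compactness are a familiar route to uniqueness, used for instance in \cite{DM} for constant mean curvature spheres. The difficulty here is the nondegeneracy. Our barrier for the linearized problem comes from the eigenfunction of the straight cylinder with the same $\lambda$, that is, from the solution at which the domains of \cite{MS} bifurcate. This barrier changes sign. It becomes positive after a transformation by Wronskians, of the classical type of Moutard and Darboux \cite{MaS}.

\section{Rephrasing the problem}\label{sec:reph}

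Fix $\lambda>(n-1)^2/4$. For $k\in[-1,0]$, let $\M^n(k)$ be $\R^n$ with the metric $dr^2+S_k(r)^2g_{S^{n-1}}$, where $S_0(r)=r$ and $S_k(r)=\sinh(\sqrt{-k}\,r)/\sqrt{-k}$ for $k<0$. The coordinate on the second factor of $\M^n(k)\times\R$ is $t$. We put
\[
\theta=S_k^{\,n-1},\qquad h=\frac{\theta'}{\theta},\qquad V(r)=\int_0^r\theta,\qquad \xi=\frac V\theta .
\]
Then $h>0$, $h'<0$, $(rh)'\ge0$ and $\xi'=1-h\xi$. On functions of $(r,t)$ the operator $\Delta+\lambda$ is
\[
L=\partial_r^2+h\,\partial_r+\partial_t^2+\lambda .
\]

Let $\Omega\subset\M^n(k)\times\R$ be a bounded domain on which \eqref{problem} holds. By \cite{KN}, $\partial\Omega$ is smooth and $u\in C^\infty(\overline\Omega)$. We call \emph{mirror} a slice $\{t=\text{const}\}$, or the product of a totally geodesic hyperplane of $\M^n(k)$ with $\R$. Each mirror is the fixed set of an isometric reflection, and the mirrors orthogonal to a horizontal or vertical geodesic foliate the space. Hence the moving plane argument of \cite{Se,KP} applies to each of these foliations. It gives a mirror of symmetry, away from which $u$ decreases strictly along the orthogonal trajectories. All these mirrors contain the maximum point of $u$, which we take as the origin. Therefore
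\begin{equation}\label{sym}
u=u(r,t)=u(r,-t),\qquad u_r\le0,\qquad u_t<0\ \text{ in }\Omega\cap\{t>0\},
\end{equation}
and the horizontal and vertical sections of $\Omega$ are centered balls and intervals. In particular $\Omega$ is \emph{invariant}, by which we always mean invariant under $O(n)\times\mathbb Z_2$.

We shall see in Proposition \ref{compact} that $\Omega$ has the form
\[
\Omega^\zeta=\{s\,y:\ y\in S^n,\ 0\le s<\zeta(y)\}\subset\R^{n+1}
\]
for a smooth invariant function $\zeta>0$. For a positive invariant $\zeta\in C^{2,\alpha}(S^n)$, let $u^\zeta$ be the positive first eigenfunction of $\Omega^\zeta\subset\M^n(k)\times\R$ with unit $L^2$ norm. Identifying $\partial\Omega^\zeta$ with $S^n$, define
\[
F(\zeta,c,k)=\Big(|\nabla u^\zeta|\big|_{\partial\Omega^\zeta}-c,\ \lambda_1(\Omega^\zeta)-\lambda\Big).
\]
This is a smooth map from an open subset of $C^{2,\alpha}_{\rm inv}(S^n)\times\R\times[-1,0]$ to $C^{1,\alpha}_{\rm inv}(S^n)\times\R$. We have to show that $F(\cdot,\cdot,-1)$ has exactly one zero.

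\section{The linearized operator}

Let $H$ be the sum of the principal curvatures of $\partial\Omega$, positive for small balls, and put
\[
Bv=\partial_\nu v+Hv\qquad\text{on }\partial\Omega .
\]
A \emph{Jacobi field} will be an invariant function $v\in C^\infty(\overline\Omega)$ with $Lv=0$ and $Bv=0$. If $\nabla u=-c\nu$ on $\partial\Omega$, then tangential differentiation of $|\nabla u|^2$ and the equation give
\begin{equation}\label{hess}
\nabla^2u\,(\nu)=cH\nu\qquad\text{on }\partial\Omega .
\end{equation}

The following computation is standard; compare \cite{PS,MS}.

\begin{proposition}\label{lin}
At a zero of $F$, the derivative $D_{(\zeta,c)}F$ is a Fredholm operator of index zero. It is an isomorphism if the corresponding domain has no nonzero Jacobi field.
\end{proposition}

\begin{proof}
A variation of $\zeta$ corresponds to a normal displacement $\delta$ of $\partial\Omega$. The derivatives $\dot u,\dot\lambda$ of the eigenfunction and of the eigenvalue satisfy
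\[
L\dot u=-\dot\lambda u,\qquad \dot u|_{\partial\Omega}=c\,\delta,\qquad \int_\Omega u\dot u=0 .
\]
By \eqref{hess}, the derivative of $F$ is $(\delta,\dot c)\mapsto(-B\dot u-\dot c,\dot\lambda)$. The map $\delta\mapsto B\dot u$ is a compact perturbation of $c$ times the Dirichlet-to-Neumann operator of $\Delta$, which proves the first assertion. For an element of the kernel, $\dot u-(\dot c/c)u$ is a Jacobi field. If it vanishes, then $\delta=0$, and the orthogonality condition gives $\dot c=0$.
\end{proof}

\section{The structure of the solutions}

From here until Section \ref{sec:cont}, $\Omega$ is an arbitrary bounded solution in $\M^n(k)\times\R$, placed as in \eqref{sym}, and $u$ is normalized by $|\nabla u|=1$ on $\partial\Omega$. We work in the flat $(r,t)$-plane.

Let $D$ be the planar region corresponding to $\Omega\cap\{r>0,\,t>0\}$. It is bounded by a segment of the axis $r=0$, a segment of the line $t=0$, and an arc $\Gamma$. We parameterize $\Gamma$ by arclength $s$, from the pole on the axis to the point $E=(\rho,0)$, which represents the equator. Its unit tangent is $(\nu_t,-\nu_r)$, where $\nu_r,\nu_t\ge0$ are the components of $\nu$. If $\kappa$ is its curvature, then $H=\kappa+h\nu_r$. Set
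\[
w=-u_t .
\]
Then $Lw=0$, and by \eqref{hess}
\begin{equation}\label{robin}
Bu=-1,\qquad Bw=0,\qquad Bu_r=0 .
\end{equation}
By Hopf's lemma and $Bw=0$ we have $w=\nu_t>0$ on $\Gamma\setminus\{E\}$. Hopf's lemma also gives $w_t(r,0)>0$ for $0\le r<\rho$.

For two solutions $f(r,t)$, $g(r,t)$ of $Lf=Lg=0$ which are smooth on $\overline\Omega$, we define the Wronskian
\[
[f,g](r,t)=\int_0^r(fg_t-gf_t)(r',t)\,\theta(r')\,dr' .
\]
The quotient $[f,g]/V$ is smooth on $\overline\Omega$, and it equals $fg_t-gf_t$ on the axis. Let $J(x,y)=(y,-x)$. Differentiating under the integral sign and using the equation, we get
\begin{equation}\label{wr}
\nabla[f,g]=\theta\,J(f\nabla g-g\nabla f),\qquad
\frac{d}{ds}[f,g]=\theta\,(fBg-gBf)\ \text{ on }\Gamma .
\end{equation}
In particular, since $dr/ds=\nu_t=w$,
\begin{equation}\label{flux}
\chi:=[u,w]\quad\text{satisfies}\quad \chi=V(r)\ \text{ on }\Gamma .
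\end{equation}

\begin{proposition}\label{structure}
The following facts hold:
\begin{enumerate}
\item The function $m(r)=w_t(r,0)/u(r,0)$ is positive and nondecreasing on $[0,\rho)$.
\item $\kappa(E)=w_t(E)>0$. Hence $w/t$ is smooth and positive on $\overline\Omega$.
\item The field $u\nabla w-w\nabla u$ has no zero in $\overline\Omega$ outside the equator.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider
\[
Z=\theta\,(uw_r-wu_r)=-\chi_t=[u,u_{tt}] .
\]
By \eqref{wr}, $\nabla Z=\theta u^2J\nabla(u_{tt}/u)$, so $\dv\big(\nabla Z/(\theta u^2)\big)=0$ in $D$. The function $Z$ vanishes on the two straight sides of $D$. On $\Gamma$ it equals $\theta\nu_r\nu_t$, which is nonnegative and not identically zero. Thus $Z>0$ in $D$. This means that $w/u$ is increasing in $r$ for $t>0$. Dividing by $t$ and letting $t\to0$ gives (1).

At $E$ we have $\kappa=-u_{tt}=w_t\ge0$ and $w=w_r=0$. If $w_t(E)=0$, differentiation of $Bw=0$ along $\Gamma$ gives $w_{rt}(E)=0$. Then $m(r)\to0$ as $r\to\rho$, contrary to (1). This proves (2).

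The field in (3) is nonzero in $D$ because $Z>0$. It equals $w\nu$ on $\Gamma$ and $u\nabla w$ on $t=0$. Finally, $\chi_t<0$ and \eqref{flux} give $\chi\ge V$ in $D$, whence $uw_t-wu_t\ge1$ on the axis. The half $t<0$ follows by symmetry.
\end{proof}

\section{Some facts on radial eigenfunctions}

This section concerns only the balls of $\M^n(k)$. Let $\mu(r)$ be the first Dirichlet eigenvalue of the ball of radius $r$. It decreases from $+\infty$ to $|k|(n-1)^2/4$. Put
\[
p(r)=-\frac{\xi\,\mu'}{\mu}=-\frac{d\log\mu}{d\log V}>0 .
\]
If $\psi$ is the first eigenfunction of that ball, normalized by $\psi'(r)=-1$, then Hadamard's formula reads
\begin{equation}\label{had}
p(r)\,\mu(r)\int_0^r\theta\psi^2=V(r).
\end{equation}

\begin{lemma}\label{radial}
The function $\xi$ is concave and $0\le\xi'\le1/n$. The function $p$ is nonincreasing, $p\ge2\xi'$, and $\mu\,\xi^2\le3/2$.
\end{lemma}

\begin{proof}
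For $k=0$ we have $\xi=r/n$. For $k<0$ we may assume by scaling that $k=-1$. Since $\xi''=(h^2-h')\xi-h$, concavity amounts to
\[
\xi\le\eta:=\frac{h}{h^2-h'}=\frac{\sinh r\cosh r}{n+(n-1)\sinh^2r}.
\]
This follows by integrating $(\theta\eta)'\ge\theta$, which holds because
\[
\eta'+h\eta-1=\frac{2\sinh^2r}{(n+(n-1)\sinh^2r)^2}.
\]
As $\xi>0$ on $(0,\infty)$ and $\xi'(0)=1/n$, we get $0\le\xi'\le1/n$.

Multiplying $\psi''+h\psi'+\mu(r)\psi=0$ by $2V\psi'$ and integrating gives the Rellich identity $V(r)=2\int_0^r\xi'\,\theta\psi'^2$. By \eqref{had},
\[
p(r)=2\,\frac{\int_0^r\xi'\,\theta\psi'^2}{\int_0^r\theta\psi'^2}\ \ge\ 2\xi'(r).
\]
Let $r_1<r_2$, with eigenfunctions $\psi_1,\psi_2$. The positive functions $\gamma_i=-\psi_i'$ solve $(\theta\gamma_i')'+\theta(\mu(r_i)+h')\gamma_i=0$. Hence
\[
\big(\theta(\gamma_1\gamma_2'-\gamma_2\gamma_1')\big)'=(\mu(r_1)-\mu(r_2))\,\theta\gamma_1\gamma_2>0,
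\]
and $\gamma_2/\gamma_1$ increases on $(0,r_1)$. Consider the probability densities proportional to $\theta\gamma_i^2\,\mathbf 1_{(0,r_i)}$. The second minus the first changes sign once, from negative to positive. Since $\xi'$ is nonincreasing, $p(r_2)\le p(r_1)$.

Finally, $\xi\,(\log(\mu\xi^2))'=2\xi'-p\le0$. So $\mu\xi^2$ is at most its limit at $r=0$, which is $n^{-2}$ times the first eigenvalue of the Euclidean unit ball. The test function $1-|x|^2$ bounds this limit by $(n+4)/(2n)\le3/2$.
\end{proof}

\section{Study of the equatorial radius}

Let $\phi(r)$ be the solution of $\phi''+h\phi'+\lambda\phi=0$ with $\phi(0)=1$, $\phi'(0)=0$. Let $R$ be its first zero, so that $\mu(R)=\lambda$. Thus $\phi$ is the eigenfunction of the cylinder $\{r<R\}$, continued beyond its boundary. We put
\[
G=\phi/\xi .
\]
The purpose of this section is to show that the equator lies after the first zero of $G$ and before its next critical point.

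\begin{proposition}\label{radius}
We have $R<\rho$ and $V(\rho)\le e\,V(R)$. Moreover $G'<0$ on $[R,\rho]$.
\end{proposition}

\begin{proof}
Write $\mu=\mu(\rho)$ and $P=p(\rho)$. Let $\psi$ be the eigenfunction of the ball of radius $\rho$ with $\psi'(\rho)=-1$.

\medskip
\emph{First step: $\mu<\lambda\le(1+P)\mu$.} On the line $t=0$,
\[
\big(\theta(\psi u_r-u\psi')\big)'=\big(m-(\lambda-\mu)\big)\,\theta u\psi .
\]
The function $\theta(\psi u_r-u\psi')$ vanishes at $0$ and at $\rho$. So $\lambda-\mu$ is a weighted mean of $m$, and it is positive. Since $m$ is nondecreasing, the same function is nonpositive on $[0,\rho]$. Hence $u/\psi$ is nonincreasing. Its limit at $\rho$ is $1$, so $u\ge\psi$. By \eqref{flux} at $E$,
\[
V(\rho)=\int_0^\rho\theta mu^2\ge\int_0^\rho\theta mu\psi
=(\lambda-\mu)\int_0^\rho\theta u\psi\ge(\lambda-\mu)\int_0^\rho\theta\psi^2 .
\]
Now \eqref{had} gives the claim. In particular $R<\rho$.

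We use on $[R,\rho]$ the variable $\sigma=\log(V(r)/V(R))\in[0,\ell]$. Since $p\ge P$ on this interval, $P\ell\le\log(\lambda/\mu)$. Therefore
\begin{equation}\label{ell}
\ell\le\frac{\log(1+P)}{P}\le\frac1{\sqrt{1+P}}<1 .
\end{equation}

\medskip
\emph{Second step: the equation for $G$.} We have $VG=\theta\phi$ and $d^2(\theta\phi)/dV^2=(h'-\lambda)\phi/\theta$. Hence
\[
G_{\sigma\sigma}+G_\sigma+QG=0,\qquad Q=(\lambda-h')\,\xi^2 .
\]
We claim that
\begin{equation}\label{Q}
Q\le Q_0:=\tfrac32+2P\qquad\text{on }[R,\rho].
\end{equation}
From $-h'\xi^2=\xi\xi''+h\xi\xi'$, $\xi''\le0$ and $h\xi\le1$ we obtain
\[
Q\le\widetilde Q:=\lambda\xi^2+\xi',\qquad \xi\xi''\ge-\xi' .
\]
Thus $\xi\widetilde Q'\ge(2\lambda\xi^2-1)\xi'$. If $2\lambda\xi(r)^2\le1$, then $\widetilde Q(r)\le1$. Otherwise $\widetilde Q$ is nondecreasing on $[r,\rho]$, and the first step and Lemma \ref{radial} give
\[
\widetilde Q(r)\le\widetilde Q(\rho)\le\tfrac32(1+P)+\tfrac12P=Q_0 .
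\]

\medskip
\emph{Third step.} At $\sigma=0$ we have $G=0$ and $G_\sigma<0$. Suppose that $G_\sigma$ has a first zero $\sigma_1\le\ell$. On $[0,\sigma_1)$ the function $X=G/G_\sigma$ goes from $0$ to $+\infty$ and satisfies $X_\sigma=1+X+QX^2$. By \eqref{Q} and Jensen's inequality,
\[
\sigma_1\ge\int_0^\infty\frac{dX}{1+X+Q_0X^2}
=\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{Q_0}+\sin\vartheta\cos\vartheta}
\ge\frac{\pi/2}{\sqrt{Q_0}+1/\pi}.
\]
By the Cauchy--Schwarz inequality,
\[
\Big(\sqrt{Q_0}+\frac1\pi\Big)^2\le\Big(Q_0+\frac12\Big)\Big(1+\frac2{\pi^2}\Big)
=(1+P)\Big(2+\frac4{\pi^2}\Big).
\]
Since $2+4/\pi^2<2.41<\pi^2/4$, we get $\sigma_1>(1+P)^{-1/2}$. This contradicts \eqref{ell}.
\end{proof}

\section{The kernel of the linearized operator}

We come to the central result of the paper.

\begin{proposition}\label{nondeg}
The domain $\Omega$ has no nonzero Jacobi field.
\end{proposition}

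For an invariant solution $g\in C^\infty(\overline\Omega)$ of $Lg=0$, we set
\[
\Psi_g=[u,g],\qquad \Phi_g=[g,w],\qquad U_g=w\,\Psi_g+u\,\Phi_g .
\]
The function $\Psi_g$ is odd in $t$, while $\Phi_g$ and $U_g$ are even. Let
\[
\tau=\frac wu,\qquad a=\theta u^2,\qquad
N=\frac{u\nabla w-w\nabla u}{|u\nabla w-w\nabla u|},\qquad \mathcal R=I-2N\otimes N .
\]
By Proposition \ref{structure}, $N$ is smooth outside the equator. In $\Omega\cap\{r>0\}$, the vector $\nabla\tau$ is a positive multiple of $N$, and $\nabla\chi=aJ\nabla\tau$ is orthogonal to it. We write $\Delta_0=\partial_r^2+\partial_t^2$.

\begin{lemma}\label{transform}
The transform $U_g$ has the following properties.
\begin{enumerate}
\item In $\Omega\cap\{r>0\}$, both $y=U_g/u$ and $y=\tau$ solve
\begin{equation}\label{yeq}
\Delta_0y=\langle\mathcal R\nabla\log a,\nabla y\rangle .
\end{equation}
If $U_g\equiv0$, then $g\equiv0$.
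\item $U_g/V$ is smooth on $\overline\Omega$ and equals $g\,(uw_t-wu_t)$ on the axis.
\item On $\Gamma\setminus\{E\}$ we have $\partial_\nu(U_g/w)=-\Phi_g/w$.
\item If $\Phi_g(E)=0$ and $d$ is the distance to $E$ in the $(r,t)$-plane, then
\[
U_g=-\theta(\rho)\,\kappa(E)\,g(E)\,d^2+O(d^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{wr}, $w\nabla\Psi_g+u\nabla\Phi_g=g\nabla\chi$. So $y=U_g/u=\tau\Psi_g+\Phi_g$ satisfies
\begin{equation}\label{grady}
\nabla y=\Psi_g\nabla\tau+\frac gu\,\nabla\chi .
\end{equation}
Take the divergence. Since $\nabla\Psi_g=aJ\nabla(g/u)$ and $\nabla\chi=aJ\nabla\tau$, the two products of gradients cancel. Moreover
\[
\Delta_0\tau=-\langle\nabla\log a,\nabla\tau\rangle,\qquad
\Delta_0\chi=\langle\nabla\log a,\nabla\chi\rangle .
\]
As $\mathcal R\nabla\tau=-\nabla\tau$ and $\mathcal R\nabla\chi=\nabla\chi$, we obtain \eqref{yeq}. The last assertion of (1) follows from \eqref{grady}, because $\nabla\tau$ and $\nabla\chi$ are independent.

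Property (2) follows from the values of the Wronskians on the axis. On $\Gamma$ the vector $\nabla\Psi_g=\theta gJ\nu$ is tangent, $u=0$ and $\partial_\nu u=-1$. This gives (3).

In (4), the functions $u,w,\Psi_g,\Phi_g$ all vanish at $E$. Their gradients there are, respectively,
\[
(-1,0),\qquad(0,\kappa),\qquad(0,-\theta g),\qquad(\theta\kappa g,0).\qedhere
\]
\end{proof}

Our barrier is the function
\[
f=\phi-\beta u,\qquad \beta=-G(\rho)>0 .
\]

\begin{lemma}\label{barrier}
We have $\Phi_f\le0$ on $\Gamma$, and
\[
\Phi_f(E)=0,\qquad f(E)<0,\qquad Bf(E)<0 .
\]
Moreover $U_f/V>0$ on $\overline\Omega$ outside the equator.
\end{lemma}

\begin{proof}
By Proposition \ref{radius}, $\phi>0$ on $[0,R)$, $\phi<0$ on $(R,\rho]$, and $G\ge G(\rho)$ on $(0,\rho]$. Since $w_t=u_{rr}+hu_r+\lambda u$,
\begin{equation}\label{phiw}
[\phi,w]=\int_0^r\theta\phi\,w_t=\theta\,(\phi u_r-u\phi').
\end{equation}
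Together with \eqref{flux} and $0\le\nu_r\le1$, this gives
\[
\Phi_f=V(r)\,\big(G(\rho)-\nu_r\,G(r)\big)\le0\qquad\text{on }\Gamma,
\]
with equality at $E$. At that point $f=\phi(\rho)<0$, and
\[
Bf=\phi'+(h+\kappa)\phi-G=\xi G'+\kappa\phi<0 .
\]

We now check the sign of $U_f$ along the boundary of $D$.

\emph{On the segment $t=0$.} The function \eqref{phiw} increases from $0$ on $(0,R)$, and then decreases to $-\theta(\rho)\phi(\rho)>0$. So it is positive, and $f/u$ is strictly decreasing in $r$. Since $\int_0^\rho\theta fw_t=\Phi_f(E)=0$, the function $f$ is first positive and then negative. Therefore $f(0,0)>0$, and $U_f=u\Phi_f>0$ for $0<r<\rho$.

\emph{On the axis.} Here $f(0,t)\ge f(0,0)>0$. So $U_f/V>0$ by Lemma \ref{transform}(2), the endpoints included.

\emph{On $\Gamma$.} The function $\Psi_f$ vanishes at both ends of $\Gamma$, and $d\Psi_f/ds=\theta\phi$ is first positive and then negative. Hence $U_f=w\Psi_f>0$ on the open arc.

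Finally, $U_f>0$ in a punctured neighborhood of $E$ by Lemma \ref{transform}(4). Thus $\{U_f\le0\}\cap D$ is a compact subset of $D$. The function $U_f/w=(U_f/u)/\tau$ is a quotient of two solutions of \eqref{yeq}, with positive denominator in $D$. By the strong maximum principle it cannot attain a nonpositive minimum in $D$. So $U_f>0$ in $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nondeg}]
Let $v$ be a Jacobi field. By \eqref{wr} and \eqref{robin}, $\Phi_v=0$ on $\Gamma$. By the two lemmas, the invariant function
\[
q=U_v/U_f
\]
is smooth on $\overline\Omega$ outside the equator. It extends continuously to the equator, with $q(E)=v(E)/f(E)$. Suppose that $M=\max q>0$.

We first show that $q(E)=M$. From \eqref{yeq} we get
\[
\Delta_0q+\big\langle2\nabla\log(U_f/u)-\mathcal R\nabla\log a,\nabla q\big\rangle=0 .
\]
The drift in this equation equals
\[
\Big(\frac2\xi-h\Big)\partial_r+2\nabla\log\frac{U_f}V+2h\langle N,\partial_r\rangle N-2(I+\mathcal R)\nabla\log u .
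\]
Near the axis, $2/\xi-h=(n+1)/r+O(r)$ and $\langle N,\partial_r\rangle=O(r)$. Since $(I+\mathcal R)N=0$, we have
\[
(I+\mathcal R)\nabla\log u=(I+\mathcal R)\nabla\log|w|\qquad\text{where }uw\neq0,
\]
and $u$ and $w$ vanish together only on the equator. Therefore
\[
q_{rr}+\frac{n+1}r\,q_r+q_{tt}+\langle b,\nabla q\rangle=0,
\]
where $b$ is locally bounded, up to the boundary, outside the equator.

Regard $r$ as the radial variable of $\R^{n+2}$. Then this is the Laplace equation with a locally bounded drift, in a smooth domain of revolution of $\R^{n+3}$. So the strong maximum principle and Hopf's lemma hold at every point outside the equator, the axis and the poles included. By Lemma \ref{transform}(3) and Lemma \ref{barrier},
\[
\partial_\nu q=q\,\Phi_f/U_f\le0
\]
at the points of the open arc $\Gamma$ where $q>0$. By continuity, $\partial_\nu q\le0$ also at the pole if $q>0$ there. Hence, if $M$ is attained outside the equator, $q$ is constant. In all cases $q(E)=M$.

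Now let $g=Mf-v$. Then $U_g\ge0$, $\Phi_g(E)=0$ and $g(E)=0$. Moreover
\[
g_r(E)=Bg(E)=M\,Bf(E)<0 .
\]
So $g(r,0)>0$ for $r$ slightly smaller than $\rho$, and for such $r$
\[
U_g(r,0)=-u(r,0)\int_r^\rho\theta\,g\,w_t<0 .
\]
This contradiction shows that $q\le0$. The same holds for $-v$, so $U_v\equiv0$, and $v\equiv0$ by Lemma \ref{transform}(1).
\end{proof}

\section{Compactness and continuation in the curvature}\label{sec:cont}

In this section the constants depend on $n$ and $\lambda$, but not on $k\in[-1,0]$ or on $\Omega$. Note that $R$ is a continuous positive function of $k$. By Proposition \ref{radius}, $C^{-1}\le\rho\le C$.

\begin{lemma}\label{ball}
We have $t\nu_r\ge r\nu_t$ on $\Gamma$. In particular $\Omega$ contains the geodesic ball $\{r^2+t^2<\rho^2\}$.
\end{lemma}

\begin{proof}
The function $\omega=tu_r-ru_t$ vanishes on the straight sides of $D$. By \eqref{robin} and a direct computation,
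\[
B\omega=0,\qquad L\omega=-h'\omega+(rh)'w .
\]
So $L\omega\ge0$ where $\omega>0$ in $D$. By Proposition \ref{structure}(2), $\omega/w$ is smooth on $\overline D$. Multiply the identity $\dv(\theta w^2\nabla(\omega/w))=\theta wL\omega$ by $(\omega/w)_+$ and integrate over $D$. There are no boundary terms, and we find $\nabla(\omega/w)_+=0$. Hence $\omega\le0$. On $\Gamma$ this is the stated inequality, and it means that $r^2+t^2$ is nonincreasing from the pole to $E$.
\end{proof}

\begin{proposition}\label{compact}
We have $\Omega=\Omega^\zeta$, with $\zeta\ge C^{-1}$ and $\|\zeta\|_{C^j(S^n)}\le C_j$ for every $j$.
\end{proposition}

\begin{proof}
\emph{First step: bounds for $u$.} The ball of Lemma \ref{ball} touches $\partial\Omega$ at the equator, where $|\nabla u|=1$. Harnack's inequality and Hopf's barrier in this ball give $\max u=u(0,0)\le C$.

Let $\Lambda=\lambda+n-1$ and $A=2\Lambda\max u$. Bochner's formula gives $\Delta|\nabla u|^2\ge-2\Lambda|\nabla u|^2$, so $|\nabla u|^2+\Lambda u^2-Au$ is subharmonic. Therefore
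\[
|\nabla u|^2\le1+Au\le C .
\]
The first inequality is an equality on $\partial\Omega$, and so \eqref{hess} yields $H\le A/2$. Since $d(\theta\nu_r)=H\,dV$ along $\Gamma$, we obtain
\begin{equation}\label{nur}
0\le\nu_r\le\tfrac12A\,\xi(r)\le Cr .
\end{equation}

\medskip
\emph{Second step: $\Omega$ is bounded and star-shaped, uniformly.} Integrating \eqref{flux} with respect to $t$, we get
\[
|\Omega|=\int_\Omega(u_t^2-uu_{tt})=2\int_\Omega u_t^2\le C\int_\Omega|u_t|=2C\int_{\Omega\cap\{t=0\}}u\le C' .
\]
By \eqref{nur} there is a uniform $r_0\in(0,\rho/2]$ such that $\nu_r\le1/2$ for $r\le r_0$. The volume bound controls the height of $\Gamma$ over $r\ge r_0$. Over $r\le r_0$ the slope of $\Gamma$ is at most $1$. So $\Omega$ has uniformly bounded diameter.

Where $r\ge r_0$, Lemma \ref{ball} gives $\nu_r\ge r/\sqrt{r^2+t^2}\ge C^{-1}$. Where $r\le r_0$, we have $\nu_t\ge1/2$ and $t\ge\rho/2$. Thus $r\nu_r+t\nu_t\ge C^{-1}$ on $\Gamma$, and $\Omega=\Omega^\zeta$ with $\zeta\ge\rho$ and $\|\zeta\|_{C^1}\le C$.

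\medskip
\emph{Third step: curvature.} We use the following standard fact. On a uniformly Lipschitz domain with bounded second fundamental form, a solution of \eqref{problem} with bounded gradient satisfies local $C^{1,\alpha}$ estimates up to the boundary. Since $|\nabla u|=1$ there, the hodograph transformation of \cite{KN} and Schauder theory then give local estimates of all orders for $u$ and for the boundary. By \eqref{nur}, the principal curvatures $h\nu_r/(n-1)$ are bounded. So it suffices to bound $\kappa$.

Suppose that along a sequence of solutions $K_i=\max_\Gamma|\kappa|\to\infty$, the maximum being attained at $(r_i,t_i)$. Center at this point, and multiply lengths and $u$ by $K_i$. By the fact just recalled, a subsequence converges smoothly on compact sets. The limit boundary has a principal curvature $\pm1$ at the origin.

If $r_i\to0$, then \eqref{nur} shows that the limit boundary has vertical normal everywhere, which is absurd. So we may assume that $r_i$ is bounded away from zero. The limit is then a harmonic function $\bar u(r,t)$ in a planar domain bounded by a smooth Lipschitz graph. It satisfies $\bar u_r\le0$, with $\bar u=0$ and $|\nabla\bar u|=1$ on the boundary.

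If $\bar u_r\equiv0$, the boundary is straight. Otherwise $\bar u_r<0$ in the interior. The argument $\vartheta\in(-\pi/2,\pi/2)$ of the holomorphic function $-\bar u_r+\mathrm i\,\bar u_t$ is then harmonic. It has zero Neumann data, because its conjugate $\log|\nabla\bar u|$ vanishes on the boundary. Hence
\[
\int\eta^2|\nabla\vartheta|^2\le\pi^2\int|\nabla\eta|^2
\]
for every compactly supported Lipschitz function $\eta$ on the plane. The usual logarithmic cutoff (compare \cite{FV}) shows that $\vartheta$ is constant. In both cases the boundary is a line, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{sec:reph} and Proposition \ref{compact}, every bounded solution is congruent to some $\Omega^\zeta$ with $F(\zeta,c,k)=0$. Conversely, a zero of $F$ gives a bounded solution, whose center is the origin by invariance.

The set $\mathcal S=F^{-1}(0)$ is compact by Proposition \ref{compact}. By Propositions \ref{lin} and \ref{nondeg} and the implicit function theorem, the projection $\mathcal S\to[-1,0]$ is a local homeomorphism. So all its fibers have the same cardinality. By Serrin's theorem, the fiber over $k=0$ consists of the ball with first eigenvalue $\lambda$. Hence the fiber over $k=-1$ is a single point.

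Smooth dependence on $\lambda$ follows from uniqueness and from the implicit function theorem with $\lambda$ as the parameter.
\end{proof}

\section{The Faber--Krahn minimizers}

We now work in $\HH^n\times\R$ and prove Theorem \ref{FK}. For $\mathfrak m>0$ consider the problem
\begin{equation}\label{min}
\min\Big\{\int|\nabla u|^2:\ u\in H^1,\ u\ge0,\ \int u^2=1,\ |\{u>0\}|\le\mathfrak m\Big\}.
\end{equation}
We use the following results of \cite{LS} (Theorem 1.2 and Sections 3 and 4 there), which do not require the manifold to be compact. Let $u$ be a minimizer and $\Omega=\{u>0\}$.
\begin{enumerate}
\item The function $u$ is locally Lipschitz and is a first eigenfunction of $\Omega$. The set $\Omega$ has volume exactly $\mathfrak m$ and finite perimeter.
\item The boundary $\partial\Omega$ is smooth outside a closed set of codimension at least $5$ in the ambient space.
\item At each boundary point, the blow-ups of $u$ are nonzero $1$-homogeneous functions, harmonic in their positivity set. The point is regular if this set is a half-space.
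\end{enumerate}

\begin{proposition}\label{minimizers}
Problem \eqref{min} has a solution. For every solution, $\Omega=\{u>0\}$ is a smooth bounded extremal domain.
\end{proposition}

\begin{proof}
\emph{Existence.} Apply Schwarz symmetrization in the horizontal slices, and then Steiner symmetrization in $t$. We obtain a minimizing sequence supported in the set $\{2|t|\,|B_r|\le\mathfrak m\}$, where $B_r\subset\HH^n$ is the ball of radius $r$. Far from the origin, this set has either small horizontal sections or short vertical ones. Poincar\'e's inequality on these sections shows that the $L^2$ tails are uniformly small. Rellich's theorem then gives a minimizer.

\medskip
\emph{Symmetry.} We use polarization, as in \cite{BS}. Let $u$ be any minimizer. Its positivity set is connected, since otherwise one component would give a minimizer of smaller volume.

Let $\Pi$ be an open half-space bounded by a mirror, and let $u^*$ be the reflection of $u$. The function equal to $\max(u,u^*)$ in $\Pi$ and to $\min(u,u^*)$ outside is again a minimizer. Two minimizers which are positive and equal on an open set coincide, by analyticity and the connectedness of their positivity sets. Hence either $u\ge u^*$ in $\Pi$, or $u\le u^*$ in $\Pi$.

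Take as origin a point $o$ that maximizes $\int u^2e^{-\operatorname{dist}(o,\cdot)}$. Comparison with the reflected point shows that $u\ge u^*$ in $\Pi$ whenever $o\in\Pi$. Applying this to the mirror bisecting two points of a horizontal slice, or of a vertical line, we see that $u$ is invariant and nonincreasing in $r$ and in $|t|$.

\medskip
\emph{Regularity.} The singular set is invariant, and the orbits off the axis have codimension $2$. So it lies on the axis. At a boundary point of the axis with $t>0$, a blow-up is rotationally symmetric and nonincreasing in $r$ and in $t$. Its positivity set is therefore the cone over a spherical cap of $S^n$. By homogeneity this cap has first eigenvalue $n$, so it is a hemisphere. Thus $\partial\Omega$ is smooth. By Hadamard's formula and Hopf's lemma, $|\nabla u|$ is a positive constant on $\partial\Omega$.

\medskip
\emph{Boundedness.} If $r$ were unbounded on $\Omega$, almost every vertical line would meet $\partial\Omega$, and the perimeter would be infinite. Suppose that $t$ is unbounded. The section of $\Omega$ at height $T$ is a ball whose radius $\rho_T$ decreases to $0$. Put
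\[
\mathcal E(T)=\int_{\Omega\cap\{t>T\}}(1+|\nabla u|^2)>0,\qquad \mathcal G=-\mathcal E'\ge C^{-1}\rho_T^{\,n}.
\]
Test the equation on $\Omega\cap\{t>T\}$ with $u$ and with $1$, and use Poincar\'e's inequality on the sections. For large $T$ we obtain
\[
\int_{\Omega\cap\{t>T\}}|\nabla u|^2\le C\rho_T\,\mathcal G\le C\mathcal G^{1+1/n},\qquad
|\partial\Omega\cap\{t>T\}|\le C(\mathcal E+\mathcal G).
\]
The isoperimetric inequality, applied to $\Omega\cap\{t>T\}$, now gives $\mathcal E\le C(\mathcal E+\mathcal G)^{1+1/n}$. Since $\mathcal E\to0$, we get $-\mathcal E'\ge C^{-1}\mathcal E^{n/(n+1)}$ for large $T$. Then $\mathcal E$ vanishes at a finite height, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FK}]
Let $u_\lambda$ be the solution on $\Omega_\lambda$ with $|\nabla u_\lambda|=1$ on the boundary. Hadamard's formula along the smooth family $\Omega_\lambda$ gives
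\[
\frac{d}{d\lambda}|\Omega_\lambda|=-\int_{\Omega_\lambda}u_\lambda^2<0 .
\]
By Proposition \ref{minimizers} and Theorem \ref{main}, the positivity set of any minimizer of \eqref{min} is congruent to some $\Omega_\lambda$ with $|\Omega_\lambda|=\mathfrak m$. So every volume $\mathfrak m$ occurs for exactly one $\lambda$, and this $\lambda$ is the minimum in \eqref{min}. The inequality follows.

Suppose finally that $|\Omega|=\mathfrak m$ and $\lambda_1(\Omega)=\lambda$. As $\Omega$ has finite volume, it has a nonnegative first eigenfunction, and this function solves \eqref{min}. Its positivity set is congruent to $\Omega_\lambda$, is contained in $\Omega$ up to a null set, and has the same volume as $\Omega$.
\end{proof}

\end{document}
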